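# Cooper pairing in the weakly repulsive Hubbard model

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a weak on-site repulsion $U$ produces Cooper pairs on the square lattice. At low density, the two-particle density matrix of the Hubbard model has an eigenvalue of at least $\exp\big((1-o(1))/(\lambda U^2)\big)$. This holds in the ground state and at all temperatures below $\exp\big(-(1+o(1))/(\lambda U^2)\big)$. Here $\lambda$ is the Kohn–Luttinger eigenvalue, and the pair function that gives the bound has $d_{xy}$ symmetry. The proof solves the inversion problem for the Fermi curve nonperturbatively down to the pairing scale, and then crosses that scale by a variational argument.

## 1. Introduction

Feldman, Salmhofer and Trubowitz [FST4] showed that the renormalization of a strictly convex Fermi surface can be inverted to every finite order in the coupling. They did not expect convergence at zero temperature, because the ground state should be superconducting. For repulsive interactions this expectation goes back to Kohn and Luttinger [KL], who found that screening creates an attraction in some angular momentum channel. For the Hubbard model, perturbative calculations predict $d_{xy}$ pairing at low density [BK, CL] and a critical temperature $e^{-\mathrm{const}/U^2}$ [RKS]. A repulsive continuum model is analysed perturbatively in [FKST].

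The published constructions of two-dimensional Fermi liquids stay away from this effect. Disertori and Rivasseau [DR] treat a circular Fermi curve at temperatures above $e^{-c/|U|}$. Benfatto, Giuliani and Mastropietro [BGM] treat the Hubbard model in the same range, including the inversion problem. Feldman, Knörrer and Trubowitz [FKT] reach zero temperature for asymmetric Fermi curves, where pairing is suppressed.

In this paper we prove that the pairing takes place. An expansion around the normal state can at best approach the scale at which the Cooper amplitude diverges. Just above that scale we therefore add a positive operator $K$ which cancels the attraction. The modified model can be controlled below the pairing scale, also in a pair field. Two trace inequalities then force $K$, which counts pairs, to have a large expectation in the original model.

In the rest of this introduction we define the model and state the result.

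### 1.1 The model

On the Fock space over $(\mathbb Z/L\mathbb Z)^2$ let
$$H=\sum_{\mathbf k,\sigma}E(\mathbf k)\,c^*_{\mathbf k\sigma}c_{\mathbf k\sigma}+U\sum_{\mathbf x}n_{\mathbf x\uparrow}n_{\mathbf x\downarrow},\qquad U>0 .$$
The function $E$ includes the chemical potential, and is smooth and even. It is negative inside and positive outside a closed curve $S_E\subset(-\pi/3,\pi/3)^2$ of positive curvature, on which $\nabla E\neq0$. The main example is
$$E(\mathbf k)=4-2\cos k_1-2\cos k_2-\epsilon_F,\qquad 0<\epsilon_F<1. \tag{1}$$

### 1.2 The Kohn–Luttinger operator

Let $d\mu$ be arc length on $S_E$ divided by $(2\pi)^2|\nabla E|$, and let
$$\mathcal L(\mathbf q)=\int\frac{d\mathbf p}{(2\pi)^2}\,\frac{1_{E(\mathbf p)<0}-1_{E(\mathbf p+\mathbf q)<0}}{E(\mathbf p+\mathbf q)-E(\mathbf p)} .$$
Let $\mathcal K$ be the operator with kernel $\mathcal L(\mathbf k+\mathbf k')$ on $L^2(S_E,\mu)$, compressed to the orthogonal complement of the constants. We shall see that it is Hilbert–Schmidt. Our hypothesis is:

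**(KL)** The lowest eigenvalue $-\lambda$ of $\mathcal K$ is negative and simple, and its normalized real eigenfunction $\varphi$ is smooth and even.

We regard $\varphi$ as a function of the polar angle $\theta$.

**Proposition 1.** *The dispersion relation (1) satisfies (KL) for all small $\epsilon_F$. The function $\varphi$ is odd in $k_1$ and in $k_2$, and $\lambda=(1+O(\epsilon_F))\,\epsilon_F^2/(40960\pi^2)$.*

This confirms the calculations of [BK, CL]. The proof is in Appendix B.

### 1.3 The pairing theorem

For a pair function $\Phi$ set
$$P(\mathbf x)=L^{-2}\sum_{\mathbf k,\mathbf k'}\Phi(\mathbf k,\mathbf k')\,e^{i(\mathbf k+\mathbf k')\cdot\mathbf x}c_{\mathbf k\uparrow}c_{\mathbf k'\downarrow},\qquad B(\mathbf x)=P(\mathbf x)/\|\Phi\|_2,$$
where $\|\Phi\|_2^2=L^{-4}\sum|\Phi|^2$. In a Slater determinant, $B^*B$ has expectation at most $1$. A large expectation is Yang's signature of pair condensation [Y]. Throughout, $o(1)$ refers to $U\to0$.

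**Theorem 1.** *Assume (KL). For every sufficiently small $U$ there are numbers $\Omega$ and $T$, both of the form $\exp\big(-(1+o(1))/(\lambda U^2)\big)$, a convex curve $S$ close to $S_E$, and a pair function*
$$\Phi(\mathbf k,\mathbf k')=\varphi\big(\theta(\mathbf k-\mathbf k')\big)\,\zeta(\mathbf k,\mathbf k')$$
*with the following property. Here $\zeta\ge0$ is a smooth symmetric cutoff to $|\mathbf k+\mathbf k'|\le\Omega$ and to distances $O(\Omega)$ from $S$. If $\omega_L$ is a ground state of $H$, or a Gibbs state at a temperature at most $T$, then*
$$\liminf_{L\to\infty}\ L^{-2}\sum_{\mathbf x}\omega_L\big(B(\mathbf x)^*B(\mathbf x)\big)\ \ge\ \exp\frac{1-o(1)}{\lambda U^2}.$$

The operator $B$ extends over a distance $1/\Omega$, the coherence length on a logarithmic scale. It involves $O(1/\Omega)$ one-particle states, so the exponent is the largest possible for this $B$. The theorem does not assert long-range order. It follows from the more detailed Theorem 2 in Section 3.

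Several tools come from earlier work:

- Sectors are due to [FMRT].
- Norms with one, three and five fixed sectors, and the nonperturbative use of overlapping loops, are due to [FKT].
- The Wick ordered flow equation is from [S].
- The stepwise dressing of the propagator follows [BGM].
- Moving loop momenta along the Fermi curve to gain regularity follows [FST2].
- The linearization of $P^*P$ is that of Bogoliubov's approximating Hamiltonian.

## 2. Preliminaries

### 2.1 Scales and norms

Fix a large integer $m$, put $M=m^5$, and then fix a large integer $n_0$. Finally $U$ is taken small. Let
$$\ell_j=(n_0m^{3j})^{-1},\qquad\varepsilon_j=\ell_j^{5/3},\qquad \Lambda=\log(1/U).$$
We drop the index $j$ when it is clear. The constants in $\lesssim$ and $O(\cdot)$ do not depend on $U$ or on the scale. The letter $\gamma$ denotes a positive absolute constant that may change from line to line.

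Momenta are $k=(k_0,\mathbf k)\in\mathbb R\times\mathbb T^2$. Until Section 5.4 we work at zero temperature and in infinite volume. For a function $f$ of one or several momenta, on a set $O$, let
$$\|f\|_{j,O}=\inf\Big\{\int(1+\varepsilon_j|x|)^3\,d|\varrho|(x)\ :\ f(k)=\int e^{ik\cdot x}d\varrho(x)\ \text{ on }O\Big\},$$
where $\varrho$ is a complex measure on copies of $\mathbb R\times\mathbb Z^2$.

This norm is submultiplicative, and it decreases when $O$ shrinks or $j$ grows. It dominates $\varepsilon_j^{|a|}|\partial^af|$ for $|a|\le3$. A smooth bump adapted to a box with sides at least of order $\varepsilon_j$ has norm $O(1)$. We also use:

**(V)** Let $\varepsilon_j\le r\le\varepsilon_h$ and $\|f\|_{h,O}\le1$. If the arguments of $f$ are moved within $O$ by affine functions of size $O(r)$, the change of $f$ has norm $O(r/\varepsilon_h)$ at scale $j$. The remainder of its first order Taylor expansion has norm $O(r^2/\varepsilon_h^2)$.

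To see this, expand the exponential for $|x|\le1/r$ and use the weight for $|x|>1/r$.

### 2.2 The interacting Fermi curve

Let $\delta=1/100$. Let $\mathcal Q$ be the set of sequences $Q=(Q_h)_{0\le h\le U^{-3}}$ such that each $Q_h$ is even in $\mathbf k$, is supported in $|k_0|\le4\varepsilon_h$, satisfies $Q_h(-k)=\overline{Q_h(k)}$, and obeys
$$\|Q_h\|_{h,O}\le U^{1/2}\varepsilon_h^{2-\delta}\quad\text{for every ball $O$ of radius }\varepsilon_h. \tag{2}$$
For larger $h$ put $Q_h=0$. The set $\mathcal Q$ is convex, and compact in $C^2$. Define
$$A_j=ik_0-E-\sum_{h<j}Q_h,\qquad e_j=-A_j(0,\cdot),\qquad e=e_\infty,\qquad X=\nabla^\perp e.$$
By (2), $\nabla e$ is Hölder continuous with exponent $1-\delta$, uniformly in $Q$. We call $Q$ *admissible* if for all $h$
$$|\nabla^\perp e_h\cdot\nabla Q_h(0,\cdot)|\le U^{1/2}\varepsilon_h^{1.05}\quad\text{on }\{|e_h|\le\varepsilon_h\}. \tag{3}$$

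**Lemma 1.** *If $Q$ is admissible, then $S=\{e=0\}$ is a symmetric closed $C^2$ curve. Its position and curvature differ from those of $S_E$ by $O(U^{1/2})$.*

*Proof.* Only the curvature needs an argument. Restrict $Q_h(0,\cdot)$ to a tangent line of $S$, within distance $\varepsilon_h^{1.03}$ of the point of tangency. There $|e_h|\le\varepsilon_h$, and the direction of the line is within $O(\varepsilon_h^{1-\delta})$ of that of $\nabla^\perp e_h$. By (2) and (3), the first derivative of the restriction is $O(U^{1/2}\varepsilon_h^{1.05})$ and the third is $O(U^{1/2}\varepsilon_h^{-1.01})$. By interpolation the second is $O(U^{1/2}\varepsilon_h^{0.02})$. Sum over $h$. ∎

From now on $Q$ is admissible. Let $\mathbf p(\theta)$ be the point of $S$ with polar angle $\theta$. Let $\mathbf v(\theta)=\nabla e(\mathbf p(\theta))$, and define the real number $z(\theta)=1+O(U^{1/2})$ by $iz=\partial_{k_0}A_\infty(0,\mathbf p(\theta))$. Let $d\mu_U$ be arc length on $S$ divided by $(2\pi)^2z|\mathbf v|$, viewed as a measure in $\theta$. Its density tends uniformly to that of $\mu$ as $U\to0$.

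### 2.3 Covariances

Fix a smooth even $\chi$, nonincreasing on $[0,\infty)$, equal to $1$ on $[0,\frac14]$ and to $0$ on $[\frac12,\infty)$. Let $\tilde e_j$ be $e$ smoothed at length $\ell_j$ with an even mollifier. Then $|\tilde e_j-e|\lesssim\ell^{2-\delta}$, and $|\partial^a\tilde e_j|\lesssim\ell^{2-\delta-|a|}$ for $|a|\ge2$. With $r_j^2=k_0^2+\tilde e_j^2$ set
$$\chi_j=\chi(r_j/\varepsilon_j),\qquad\chi_j^+=\chi(r_j/8\varepsilon_j),\qquad\mathcal S_j=\{|k_0|<\varepsilon_j,\ |e|<\varepsilon_j\}.$$
Thus $\chi_j$ is supported in the shell $\mathcal S_j$, and $\chi_j^+=1$ on $\mathcal S_j$. For $j\le t\le j+1$ define
$$C_{\rm UV}=\frac{1-\chi_0}{A_0},\qquad C_j=\frac{\chi_j}{A_j-\chi_jQ_j}-\frac{\chi_{j+1}}{A_{j+1}},\qquad D_t=(j+1-t)C_j+\sum_{h>j}C_h. \tag{4}$$
We write $\int dp=\int d\theta\int_\theta$, where $\int_\theta$ integrates over the frequency and the radial momentum.

**Lemma 2.** *Let $j\le t\le j+1$.*

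1. *Fix $\theta$, and put $y=\mathbf v(\theta)\cdot(\mathbf k-\mathbf p(\theta))$ and $r^2=k_0^2+y^2$. On $|\mathbf k-\mathbf p(\theta)|\lesssim\ell$ we have $\|C_j\|_j\lesssim\varepsilon^{-1}$ and $\|C_j-c_j\|_j\lesssim\varepsilon^{-0.9}$, where*
$$c_j(k_0,y)=\frac{\chi(r/\varepsilon_j)-\chi(r/\varepsilon_{j+1})}{iz(\theta)k_0-y}.$$
2. *$\int_\theta|D_t|\le C\varepsilon$ with $C$ independent of $M$. Moreover $\int_\theta|X\cdot\nabla D_t|\lesssim\varepsilon^{0.1}$ and $|X\cdot\nabla C_j|\lesssim\varepsilon^{-1.9}$.*
3. *There is an increasing Lipschitz function $b(t)$, with $b(j)=j\log M$, such that*
$$\int_\theta C_jD_t=O(\varepsilon^{0.1}),\qquad\int_\theta2\operatorname{Re}(\overline{C_j}D_t)=b'(t)\frac{d\mu_U}{d\theta}+O(\varepsilon^{0.1}).$$

*Proof.* Work on the box $|k_0|,|y|\le2\varepsilon$, $|\mathbf k-\mathbf p(\theta)|\lesssim\ell$, which contains the relevant supports.

If $\varepsilon_h\gtrsim\ell$, then by (V) $Q_h$ differs from its affine Taylor polynomial at $(0,\mathbf p(\theta))$ by $O(\varepsilon_h^{-\delta}\ell^2)$ in norm. If $\varepsilon_h\lesssim\ell$, that polynomial has norm $O(\varepsilon_h^{1-\delta}\ell)$. So does $Q_h$ itself when $h\le j$, since $O(\ell/\varepsilon_h)$ balls cover the box. Now
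$$C_j=\frac{\chi_j-\chi_{j+1}}{A_{j+1}+(1-\chi_j)Q_j},$$
and the denominator is $izk_0-y+O(\ell^{2-\delta})$ in norm, with $\ell^{2-\delta}\le\varepsilon^{1.19}$. Likewise $\tilde e_j=y+O(\ell^{2-\delta})$, together with all derivatives in the rescaled box. A Neumann series gives part 1.

Part 2 follows by summing part 1 over scales, because $X\cdot\mathbf v(\theta)=O(\varepsilon_h^{1-\delta})$ on $\mathcal S_h$ at angle $\theta$.

For part 3 replace each $C_h$ by $c_h$ and use polar coordinates in $(y,k_0)$, with
$$\oint\frac{d\phi}{(iz\sin\phi-\cos\phi)^2}=0,\qquad\oint\frac{d\phi}{z^2\sin^2\phi+\cos^2\phi}=\frac{2\pi}z,$$
and $\int\big(\chi(r/\varepsilon_j)^2-\chi(r/\varepsilon_{j+1})^2\big)\,dr/r=\log M$. ∎

### 2.4 Sectors

Divide the circle into arcs $\sigma$ of length $\pi\ell_j$, and let $-\sigma$ denote the antipodal arc. Let $O_\sigma$ consist of the $k\in\mathcal S_j$ whose angle lies in $\sigma$ or in an adjacent arc. Let $\rho_\sigma(\theta)$ be a smooth partition of unity subordinate to these enlarged arcs.

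A kernel $f$ with $n$ legs is a function of incoming momenta $k_i\in\mathcal S_j$ with sum zero. Spin and charge indices are suppressed, and are summed in norms. Since $S\subset(-\pi/3,\pi/3)^2$, there is no umklapp for $n\le6$.

Let $\|f\|_{\boldsymbol\sigma}$ be the norm of $f$ on $\prod O_{\sigma_i}$, and let $|f|_j=\max_{\boldsymbol\sigma}\|f\|_{\boldsymbol\sigma}$. With $g(p)=\lfloor(p-1)/2\rfloor$ put
$$\nu_j(f)=\max\ \varepsilon^{n/2-2}\,\ell^{\,n/2-1-g(p)}\sum\|f\|_{\boldsymbol\sigma}.$$
The maximum is over all choices of $p\ge1$ legs and of their sectors, and the sum is over the sectors of the other legs. In particular $|f|_j\le\varepsilon^{2-n/2}\nu_j(f)$.

**Lemma 3.** *If $\mathbf k_1+\dots+\mathbf k_4=0$ and each $\mathbf k_i$ is within $O(\varepsilon)$ of $S$, then the product of the two smallest of $|\mathbf k_1+\mathbf k_2|$, $|\mathbf k_1+\mathbf k_3|$, $|\mathbf k_1+\mathbf k_4|$ is $O(\varepsilon)$.*

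This is a form of the parallelogram lemma of [FMRT]. A proof is in Appendix A.

**Lemma 4.** *We have $|f|_{j+1}\le|f|_j$. With $C$ independent of $M$,*
$$\nu_j(f)\le C\varepsilon^{n/2-2}|f|_j\quad(n=2,4),\qquad\nu_{j+1}(f)\le C^nM^{-n/40}\nu_j(f)\quad(n\ge6).$$

*Proof.* The first statement is monotonicity of the norm, and the case $n=2$ is clear.

For $n=4$ only $p\le2$ needs counting. Fix $\sigma_1$. Say that $|\mathbf k_1+\mathbf k_4|$ is the smallest pair sum and that $|\mathbf k_1+\mathbf k_3|$ is the next. If $\sigma_3$ is at angle $\vartheta$ from $-\sigma_1$, Lemma 3 leaves $O\big(1+\min(\sqrt\varepsilon,\varepsilon/\vartheta)/\ell\big)$ choices of $\sigma_4$, and then $O(1)$ choices of $\sigma_2$. The sum over $\sigma_3$ is $O(1/\ell)$.

Let $n\ge6$. A sector splits into $M^{3/5}$ finer ones, and all legs but one determine the last up to $O(n)$ choices. So a tuple has at most $C^nM^{\frac35\max(n-p-1,0)}$ refinements. Including the change of normalization, this gives the factor $C^nM^{-(n-4)/5}$ for $p\ge3$ and $C^nM^{-(n-7)/5}$ for $p\le2$. It remains to gain a factor $M^{-3/5}$ for $n=6$ and $p=1$.

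Let $\vartheta$ be the largest angle modulo $\pi$ between two of the five free sectors. By momentum conservation the fixed sector is within $O(\vartheta)$ of them, modulo $\pi$.

Tuples with $\vartheta\le\varepsilon^{0.35}$ contribute at most $C(\varepsilon^{0.35}/\ell)^2\ell\,\nu_j(f)=C\varepsilon^{0.1}\nu_j(f)$, by the bound for $p=3$. This suffices if $n_0$ is large.

For the other tuples, let $a,a'$ be the two legs that realize $\vartheta$, and refine the other three free legs. Project momentum conservation on the normal at $a'$. Every term except that of $a$ is then known up to $O(\ell_{j+1}\vartheta)$, while that of $a$ varies with the angle at a rate $\gtrsim\vartheta$. Hence $a$, and then $a'$, have $O(1)$ refinements. This is the required gain. ∎

## 3. The variational argument

**Theorem 2.** *Assume (KL) and let $U$ be small. There are $\Omega$ and $\Phi$ as in Theorem 1, with $\|\Phi\|_2^2\lesssim\Omega^3$ for large $L$, and numbers*
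$$s\asymp U^{-1/10},\qquad T\asymp\Omega e^{-3s},\qquad\Delta=s^{-1/4}T,\qquad\tau=1/\Omega,$$
*with $1/(\tau T)\in\mathbb N$, such that the following holds. For $\alpha\in\{0,\Delta\}$ put*
$$K_\alpha=\sum_{\mathbf x}\Big(\frac1sP^*P-\alpha(P+P^*)\Big)(\mathbf x),\qquad\mathbb T_\alpha=e^{-\tau H/2}e^{-\tau K_\alpha}e^{-\tau H/2}.$$
*There are real numbers $f(\alpha)$ such that, for $\beta=1/T$ and for $\beta=2/T$,*
$$\limsup_{L\to\infty}\Big|\frac1{\beta L^2}\log\operatorname{Tr}\mathbb T_\alpha^{\beta/\tau}+f(\alpha)\Big|\lesssim T^2, \tag{5}$$
*and*
$$f(0)-f(\Delta)=(3+o(1))\,s\Delta^2. \tag{6}$$

*Proof of Theorem 1.* Let $L$ be large and $n=1/(\tau T)$. Write $F_T$ for the free energy and $E_0$ for the ground state energy of $H$.

For Hermitian matrices, $\operatorname{Tr}e^{A+A'}\le\operatorname{Tr}(e^{A/n}e^{A'/n})^n$ [A]. With (5) this gives
$$F_T(H+K_0)\ge L^2\big(f(0)-CT^2\big).$$

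Since $(P-s\Delta)^*(P-s\Delta)\ge0$, we have $K_\Delta\ge-L^2s\Delta^2$. Hence $\|\mathbb T_\Delta\|\le e^{-\tau(E_0-L^2s\Delta^2)}$. On the other hand $\|\mathbb T_\Delta\|^n\ge\operatorname{Tr}\mathbb T_\Delta^{2n}/\operatorname{Tr}\mathbb T_\Delta^n$. Using (5) at both temperatures,
$$E_0\le L^2\big(f(\Delta)+s\Delta^2+CT^2\big).$$

Let $\omega_L$ belong to the temperature $T'\in[0,T]$. The free energy decreases with temperature, so by the Gibbs variational principle
$$F_T(H+K_0)\le F_{T'}(H+K_0)\le F_{T'}(H)+\omega_L(K_0)\le E_0+\omega_L(K_0).$$
Combining these bounds with (6),
$$L^{-2}\omega_L(K_0)\ge(2+o(1))s\Delta^2-CT^2\ge T^2,$$
because $s\Delta^2=s^{1/2}T^2$. The average of $\omega_L(B^*B)$ is therefore $\gtrsim T^2/\Omega^3\asymp e^{-6s}/\Omega$. Finally $s=o(U^{-2})$. ∎

## 4. Bounds with scales

### 4.1 One step

Let $\mathsf E_C$ denote Grassmann Gaussian convolution with covariance $C$. An action $W$ has antisymmetric kernels $W_n$. Its norm at radius $R$ is $\sum_{n\ge2}R^n\nu_j(W_n)$, and its constant term is taken per unit volume.

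We first integrate out $C_{\rm UV}$. Then, given $W_j$, we set
$$W_t=-\log\mathsf E_{(t-j)C_j}e^{-W_j},\qquad\mathcal W_t=\mathsf E_{D_t}W_t\qquad(j\le t\le j+1).$$
Before step $j$ begins we subtract from the action the quadratic form with kernel
$$Q_j^{\rm out}=\chi_j^+\,\mathcal W_2,$$
where $\mathcal W_2$ is the two-legged kernel at the end of the previous step. Thus $\mathcal W_2=0$ on $\mathcal S_j$ at the start of step $j$. Eventually we shall choose $Q$ equal to what is subtracted.

Differentiation gives the Wick ordered equation [S]:

**(W)** $\partial_t\mathcal W_t$ is the sum of all graphs in which two vertices $\mathcal W_t$ are joined by one line $C_j$ and by $r-1\ge0$ lines $D_t$. No line joins a vertex to itself.

We use the fermionic tree expansion in the following form [SW, PS]. The truncated expectation of $r$ monomials of degrees $n_i$ is a sum of at most $r!\,C^{n_1+\dots+n_r}$ terms. Each term is a product of covariances along a spanning tree, times an average of determinants. If the covariance has determinant bound $\kappa$, each determinant is at most $\kappa$ to the number of legs in it.

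A Gram constant is a determinant bound. By [PS, Theorems 1.3 and 2.4], time-ordered Gram covariances have such bounds as well, and this includes $1/A_0$, uniformly in temperature and volume.

**Lemma 5.** *There is a $C_0$ independent of $M$ such that the following holds at all radii $R\ge1$.*

1. *Convolution with $(t-j)C_j$ or $\pm D_t$ does not increase the norm, from radius $C_0R$ to radius $R$. On a ball of fixed small size, $W_t-\mathsf E_{(t-j)C_j}W_j$ is analytic in $W_j$ and vanishes to second order, with the same loss of radius. Its constant term is $O(\varepsilon^2\|W_j\|)$.*
2. *Consider the terms of (W) with $n\le6$ external legs. For any two actions at the vertices, those with $r\ge3$ sum to at most $\mathrm{const}\cdot\ell\,\varepsilon^{2-n/2}$ times the product of their norms at radius $C_0$, in the norm $|\cdot|_j$. For $r\ge5$ the factor $\ell$ improves to $\ell^2$.*

*Proof.* Write each vertex as a superposition of monomials $\int dy\prod_i(\rho_{\sigma_i}\psi)(y+x_i)$. By Lemma 2, the covariances $\rho_\sigma\rho_{\sigma'}C_j$ and $\rho_\sigma\rho_{\sigma'}D_t$ have squared Gram constants at most $C\varepsilon\ell$, with $C$ independent of $M$. A tree line has norm $O(1/\varepsilon)$ and conserves the sector up to neighbours.

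With one sector fixed, a vertex with $n_i$ legs has size $\varepsilon(\varepsilon\ell)^{1-n_i/2}\nu_j$. Multiplying these factors along a tree with $n$ external legs gives $\varepsilon(\varepsilon\ell)^{1-n/2}$, as required. The weight of the result is at most the product of the weights of its vertices and lines, up to a constant per vertex.

Suppose that $p$ external sectors are fixed, $p'$ on one side of a tree line and $p''$ on the other. We sum over the sector of the line on one side and regard it as fixed on the other. If $p''=0$ we sum on the first side. Otherwise one of the two choices gives $g(p')+g(p''+1)=g(p)$ or $g(p'+1)+g(p'')=g(p)$. Induction on the tree gives the factor $\ell^{g(p)}$. This proves part 1.

For part 2 let $q=3$ or $5$. Expand $q-1$ rows of the determinant of $D_t$-lines. This costs a polynomial in $r$, and each extracted line is $O(\varepsilon\ell)$ in position space. Together with $C_j$, there are now $q$ lines that conserve sectors. Sum over their sectors at the first vertex, which has $a$ fixed external legs, and regard them as fixed at the second. If $a=0$, one extra sector sum costs $1/\ell=\ell^{g(0)}$. The gain in the exponent of $\ell$ is
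$$g(a)+g(n-a+q)-g(n)\ge(q-1)/2.\qquad∎$$

Fix $R=C_0^5$ and write $\|\cdot\|_j$ for the norm of an action at this radius. Take $M$ so large that, by Lemma 4, the part with $n\ge6$ has norm at scale $j+1$ and radius $R$ at most half its norm at scale $j$ and radius $1$. This recovers all losses of radius within a step. By Lemma 5,
$$\mathcal W_t-\mathcal W_j=O(\|\mathcal W_j\|_j^2).$$

The covariance $C_{\rm UV}$ decays rapidly in position space and has a finite determinant bound. So the first integration converges for small $U$, and gives kernels of size $O(U)$, and $O(U^2)$ for $n\ge6$.

### 4.2 The flow down to the pairing scale

Let $V_t$ be the four-legged kernel of $\mathcal W_t$, with bare value $Uv$, where $v$ is a constant spin tensor. Put
$$N=N_t=U+\sup_{t'\le t}|V_{t'}|,\qquad s_0=U^{-1/10},$$
each $V_{t'}$ being measured at its own scale.

**Theorem 3.** *For admissible $Q$ there is a number $b_c=(1+o(1))/(\lambda U^2)$, continuous in $Q$, such that $N_t\lesssim1/s_0$ for $b(t)\le b_c-s_0$. In this range the functions $Q_j^{\rm out}$ satisfy (2) and (3).*

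*Proof.* We assume $N_t\le U^{1/20}$ and improve this bound.

By Lemmas 4 and 5, the kernels with $n\ge6$ have norm $O(N^2)$. Then (W) gives $\nu_j(\mathcal W_2)\lesssim N^2\ell$, and
$$\partial_tV=L_{12}+L_{13}+L_{14}+O(N^3\ell). \tag{7}$$
Up to a constant and the contraction of indices,
$$L_{12}=\int dp\;V(k_1,k_2,p,p')\,C_j(p')\,D_t(p)\,V(-p',-p,k_3,k_4),\qquad p'=-q-p,\quad q=k_1+k_2 .$$
This is a particle–particle (pp) term if legs 1 and 2 have the same charge, and a particle–hole (ph) term otherwise.

*Step 1: the loop.* At fixed $p$, the coefficient of $D_t(p)$ has norm $O(N^2/\varepsilon)$. So the momenta $p$ in an angular set of measure $\eta$ contribute $O(\eta N^2)$. By Lemma 3,
$$\|L_{12}\|_{\boldsymbol\sigma}\lesssim N^2\varepsilon^{1/2}\quad\text{if $\sigma_1$ and $-\sigma_2$ are at angle at least }\varepsilon^{1/4}. \tag{8}$$

Let $F(k,p)=V(k,-k,p,-p)$, in either channel, and define
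$$[F]^2=\max_\sigma\int d\theta\sup_{\theta(p)=\theta}\|F(\cdot,p)\|_{j,O_\sigma}^2 .$$
By (7) and (8),
$$\partial_tF=-\int dp\,F(\cdot,p)\,Y(p)\,F(p,\cdot)+\mathcal R,\qquad[\mathcal R]\lesssim N^2\varepsilon^{1/8}. \tag{9}$$
In the ph channel $Y$ is a constant tensor times $C_jD_t$. In the pp channel, spin symmetry reduces $F$ to the scalar amplitude for $(k{\uparrow},-k{\downarrow})\to(p{\uparrow},-p{\downarrow})$, and $Y=2\operatorname{Re}(\overline{C_j}D_t)$.

Let $\bar F(\theta,\theta')$ be the restriction of $F$ to $S$ at frequency zero. In the pp channel it is real and symmetric, by complex conjugation and by reversal of all lines.

*Step 2: the first scales.* Let $j_1=\lceil C_1\Lambda\rceil$ with a large constant $C_1$. For $t\le j_1$, (7) gives $N\lesssim U$ and $V_t=Uv+O(U^2\Lambda)$.

Insert this back into (7). Up to $O(U^3\Lambda^2)$, $V_{j_1}$ is the bare vertex plus the second order one-loop graphs. (Tadpole insertions carry a factor $C_{\rm UV}$ on an external leg, and vanish on $\mathcal S_1$.) For the scalar pp amplitude there are two such graphs. The ladder graph is a constant. The crossed graph is minus the particle–hole bubble at $\mathbf k+\mathbf k'$.

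By (8), the contribution of step $h$ to that bubble has $[\,\cdot\,]$-norm $O(\varepsilon_h^{1/8})$. As $U\to0$ it converges to its value at $Q=0$. Summing over $h$,
$$\bar F_{j_1}=U'+U^2\mathcal L_U,\qquad U'=U(1+o(1)),\qquad\sup_\theta\|\mathcal L_U(\theta,\cdot)\|_{L^2}\lesssim1, \tag{10}$$
where $\mathcal L_U\to\mathcal L(\mathbf k+\mathbf k')$ in Hilbert–Schmidt norm.

Regard $\bar F_{j_1}$ as an operator on $L^2(\mu_U)$. The large constant term splits off the constant functions. By (KL), the lowest eigenvalue is simple and equals $-(\lambda+o(1))U^2$, and its eigenfunction $\varphi_U$ tends to $\varphi$. All other eigenvalues exceed $-\lambda'U^2$ for a fixed $\lambda'<\lambda$. We define $b_c$ by writing the lowest eigenvalue as $-1/(b_c-b(j_1))$.

*Step 3: slow variation.* Fix $j\ge j_1$, a sector $\sigma$ at scale $j$, and $k_*\in O_\sigma$. For $t\le j+1$ let
$$u_t(p)=\|F_t(\cdot,p)-F_t(k_*,p)\|_{j,O_\sigma}.$$
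By (V), $u_t\lesssim\varepsilon_j^{1/3}$ at $t=\lfloor j/4\rfloor$.

Let $Z$ be the set of angles within $C\varepsilon_j^{1/16}$ of $\pm\sigma$. For later $t$, (8) and (9) show that the supremum of $u_t$ outside $Z$ grows at a rate at most $CN\sup u_t+C\varepsilon_j^{1/16}$. Since $e^{CNj}\le\varepsilon_j^{-1/100}$, it stays $O(\varepsilon_j^{1/20})$. The same argument applies to the second variable. Hence
$$[F_t-\bar F_t]\lesssim\varepsilon^\gamma\qquad(t\ge j_1). \tag{11}$$

*Step 4: the ladders at $q=0$.* Insert (11) and part 3 of Lemma 2 in (9). In the norm $\sup_\theta\|\cdot\|_{L^2}$ we obtain
$$\partial_t\bar F^{\rm ph}=O(\varepsilon^\gamma),\qquad\partial_t\bar F^{\rm pp}=-b'(t)\,(\bar F^{\rm pp})^2+O(\varepsilon^\gamma).$$
So $[F^{\rm ph}_t-Uv]\lesssim U^2\Lambda$.

Without the error term, the pp equation has the solution
$$F^0=\bar F_{j_1}G,\qquad G=(1+\tilde b\,\bar F_{j_1})^{-1},\qquad\tilde b=b(t)-b(j_1).$$
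By the spectral theorem, $U^2\|G\|\lesssim1/(b_c-b(t))$. Apply $(1+\tilde b\bar F_{j_1})G=1$ to the constant function and use (10). This gives
$$U'\|G1\|\lesssim\frac U{1+U\tilde b}+U^2\|G\|.$$
The rows of $F^0$ therefore have $L^2$ norms $O(w_t)$, where
$$w_t=\frac U{1+U\tilde b}+\frac1{b_c-b(t)} .$$
Since $\int w_t\,dt\lesssim\Lambda$, Gronwall's inequality amplifies the error by at most a fixed power of $1/U$. For $C_1$ large we conclude that
$$[F^{\rm pp}_t-F^0]\le U^{10},\qquad[F_t^{\rm pp}]\lesssim w_t. \tag{12}$$

*Step 5: the bound on $V$.* Let $a_h=\sup_{h\le t\le h+1}|\partial_tV|_h$. Let $a_{-1}=O(U^2)$ bound the increment from $C_{\rm UV}$, with $\varepsilon_{-1}=1$.

Put $\eta=U^3$ and let $j\ge j_1$. Call $p$ *generic* if its angle is at least $\eta$ away from $\pm\sigma_1$ and $\pm\sigma_2$. For generic $p$, Lemma 3 confines the integrand of $L_{12}$ to $|q|\lesssim\varepsilon/\eta$. Apply (V) to each earlier increment of $V$. Replacing either vertex by its value $F$ at $q=0$ then costs at most a constant times
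$$d_j=\sum_{h\le j}\min\Big(1,\frac{\varepsilon_j}{\eta\,\varepsilon_h}\Big)a_h\lesssim\Lambda\max_{h\le j}a_h .$$
Writing $L_{12}(F,F)$ for the loop after this replacement, we obtain
$$L_{12}=L_{12}(F,F)+O\big(d_j[F]+d_j^2+\eta N^2\big),\qquad|L_{12}(F,F)|_j\lesssim[F]^2. \tag{13}$$

Let $m_j=U+1/(b_c-b(j))$. It increases with $j$, and $\sum m_j^2\lesssim1$. Induction in (13) gives $a_j\lesssim m_j^2$ and $d_j\lesssim\Lambda m_j^2$. The pp terms then sum to $O(1/s_0)$, because $\int w_t^2\,dt\lesssim1/s_0$. In the ph terms we may replace $F$ by $Uv$, with total error $O(U\Lambda+\Lambda^2s_0^{-3})$.

It remains to bound $U^2\sum_{j_1\le h<j}\Pi_h(q)$ on a sector tuple of scale $j$, where
$$\Pi_h(q)=\int dp\,\big(D_h(p)D_h(p+q)-D_{h+1}(p)D_{h+1}(p+q)\big).$$
Each $\Pi_h$ has norm $O(1)$, and we claim that the sum does too.

Nongeneric angles contribute $O(\eta)$ for each of the $O(U^{-2})$ scales. Generic angles contribute only where $|q|\lesssim\varepsilon_h/\eta$. We may therefore assume that $|\mathbf q|\le\eta^2$ on the tuple. Then $\mathbf q$ is within $O(\varepsilon_j)$ of a short chord of $S$ near $\sigma_1$, so that for generic $\theta$
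$$|\mathbf v(\theta)\cdot\mathbf q|\ge c\eta|\mathbf q|-C\varepsilon_j.$$
Hence the integrand with $c_h$ in place of $C_h$ is confined to $|q|\lesssim\varepsilon_h/\eta$ as well.

By Lemma 2 and (V) we may make this replacement and put $q_0=0$. The error is $O(\varepsilon_h^{0.1}+\varepsilon_j/\varepsilon_h)$, which is summable. At angle $\theta$ what is left is $\pi_h(u)-\pi_{h+1}(u)$, where $u=\mathbf v(\theta)\cdot\mathbf q$. With $\xi_h(y)=\chi\big(\sqrt{k_0^2+y^2}/\varepsilon_h\big)$,
$$\pi_h(u)=\int\frac{\xi_h(y)\,\xi_h(y+u)\,dk_0\,dy}{(izk_0-y)(izk_0-y-u)}=\int\frac{\xi_h(y)}{izk_0-y}\,\frac{\xi_h(y-u)-\xi_h(y+u)}u\,dk_0\,dy .$$
The second form shows that $\pi_h$ has norm $O(1)$. The sum over $h$ telescopes, which proves the claim. Thus $N\lesssim1/s_0$.

*Step 6: the size of $\mathcal W_2$.* We show that during step $j$, on the intersection of $\mathcal S_j$ with any ball of radius $\varepsilon$,
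$$\|\mathcal W_2\|_j\lesssim N^2\varepsilon^2|\log\varepsilon|,\qquad|X\cdot\nabla\mathcal W_2|\lesssim N^2\varepsilon^{1.1}|\log\varepsilon|. \tag{14}$$

In (W), the terms with $r\ge5$ are $O(N^2\varepsilon\ell^2)=O(N^2\varepsilon^{2.2})$. This suffices for both bounds. The terms with $r\le2$ contain $\mathcal W_2$ itself and are handled by Gronwall's inequality.

There remain $V$ joined to $V$ by three lines, and $V$ joined to $\mathcal W_6$ by four lines. Take the momenta of the $D_t$-lines as integration variables. By Lemma 3, applied at a vertex $V$, their angles are confined to a set of measure $O(\varepsilon|\log\varepsilon|)$. Each radial integral gives $\varepsilon$, while $C_j$ and $\mathcal W_6$ each cost $1/\varepsilon$. This proves the first bound.

*Step 7: the tangential derivative.* For a configuration of $n$ momenta let $\mathfrak d=|\sum_iX(\mathbf k_i)|$. Let $\mathcal X$ be the derivative that moves $\mathbf k_i$ with velocity $X(\mathbf k_i)-\frac1n\sum_lX(\mathbf k_l)$. The field $X$ is odd and Hölder continuous, so Lemma 3 gives $\mathfrak d\lesssim\varepsilon^{1/4}$ for $n=4$. For $n=2$ we have $\mathfrak d=0$. Define
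$$x_t=\sum_{n=4,6}\ \sup\frac{\varepsilon^{n/2-1}|\mathcal X\mathcal W_n|}{\varepsilon^{0.1}+\mathfrak d}.$$

Apply $\mathcal X$ to (W). Terms with $r\ge3$, or with a factor $\mathcal W_2$, already carry a factor $\ell$. Every other term has a vertex $V$.

In such a term, move each $D_t$-momentum with velocity $X$ as well. This does not change the integral, because $\operatorname{div}X=0$. Then every leg of both vertices, and the line $C_j$, moves with velocity $X+O(\varepsilon^{1/4}+\mathfrak d)$. By part 2 of Lemma 2, a derivative on a line gains a factor $\varepsilon^{0.1}+\mathfrak d$ over its naive size. Derivatives on the vertices are controlled by $x_t$.

So $x_t$ grows at a rate $O(Nx_t+N^2)$. Passing to the next scale multiplies it by at most $M^{-0.9}$. Hence $x_t\lesssim N$.

The terms of Step 6 with $r\le4$ all have a vertex $V$ or $\mathcal W_2$, so the same computation applies to them. It gains $\varepsilon^{0.1}$ over the naive derivative, and gives the second bound in (14).

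Finally, $N\lesssim U$ for $j\le j_1$, while $\varepsilon^{\delta/2}\le U$ for $j>j_1$. Also $|X-\nabla^\perp e_j|\lesssim\varepsilon^{1-\delta}$ and $|X\cdot\nabla\chi_j^+|\lesssim\varepsilon^{-0.9}$. Thus (14) implies (2) and (3) for $Q^{\rm out}_{j+1}$. The function $Q_0^{\rm out}$ is $O(U)$.

Each step is a uniformly convergent sum of integrals that depend continuously on $Q$. So $b_c$ and the $Q_j^{\rm out}$ are continuous in $Q$. ∎

### 4.3 Solution of the inversion problem

Given $Q\in\mathcal Q$, multiply $Q_0,Q_1,\dots$ in turn by the largest factor in $[0,1]$ for which (3) holds. This is a continuous retraction onto the admissible sequences. Apply Theorem 3 to the result and form
$$\big(\vartheta_jQ_j^{\rm out}\big)_j,\qquad\vartheta_j=\min\big(1,\max(0,\,b_c-b(j)-2s_0)\big).$$
This defines a continuous map of $\mathcal Q$ into itself. By Schauder's theorem it has a fixed point. By Theorem 3 and induction on $h$, the retraction leaves the fixed point unchanged.

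We fix this $Q$. Let $j_*$ be the first $j$ with $\vartheta_j<1$. From now on we subtract exactly $Q_j$ before step $j$, so nothing changes for $j<j_*$ and nothing is subtracted for $j>j_*$. Set
$$s=b_c-b(j_*)=2s_0+O(1),\qquad\Omega=\varepsilon_{j_*}.$$
Then $\log(1/\Omega)=(1+o(1))/(\lambda U^2)$. At scale $j_*$ we have $N\lesssim1/s$ and $\nu(\mathcal W_2)\lesssim\ell$. By (12) and the spectral theorem,
$$\bar F^{\rm pp}_{j_*}=-\frac1s\,\varphi_U\otimes\varphi_U+O(U^2)\quad\text{in Hilbert–Schmidt norm}. \tag{15}$$

## 5. Proof of Theorem 2

Let $J$ be the first integer with $b(J)-b(j_*)\ge3s$, and let $T=\varepsilon_{J-1}$. Define
$$\Phi(\mathbf k,\mathbf k')=\varphi\big(\theta(\mathbf k-\mathbf k')\big)\,\chi\Big(\frac{|\mathbf k+\mathbf k'|}\Omega\Big)\,\chi\Big(\frac{\tilde e_{j_*}(\mathbf k)}\Omega\Big)\,\chi\Big(\frac{\tilde e_{j_*}(\mathbf k')}\Omega\Big).$$
It has norm $O(1)$ on sectors of scale $j_*$, and $\|\Phi\|_2^2\lesssim\Omega^3$. Since $s=o(\log(1/\Omega))$, any error with a factor $\Omega^\gamma$ is negligible even after multiplication by $e^{Cs}$.

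In the Grassmann integral for $\operatorname{Tr}\mathbb T_\alpha^{\beta/\tau}$, the operator $e^{-\tau K_\alpha}$ is inserted at the times in $\tau\mathbb Z$. Fields at sharp times contain all frequencies, so we must follow them through the earlier scales.

### 5.1 Fields at sharp times

Add to the bare action a source term $\kappa\big((\bar\eta,\psi)+(\bar\psi,\eta)\big)$, with a small constant $\kappa$. The source $\eta$ lives at the times $\tau\mathbb Z$, and its spatial momenta satisfy $|e|<\Omega$.

Vertices that contain $\eta$ are *anchored*. This means that in the monomials $\int dy\prod\psi(y+x_i)$, the time integral is replaced by $\varepsilon_j^{-1}\sum_{y_0\in\tau\mathbb Z}$. For $j\ge j_*$ we use $\tau\sum_{y_0\in\tau\mathbb Z}$. Their norms are defined by the same infimum over representations, and with the same sector sums.

Either measure gives mass $O(1/\varepsilon)$ to time intervals of length $1/\varepsilon$. The tree lines have frequencies below $\varepsilon$, so they still cost $O(1/\varepsilon)$. Hence Lemmas 4 and 5 hold for anchored vertices. For $j<j_*$, rescaling gains an additional factor $1/M$ from the normalization of the time sum.

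The source term has norm $O(\kappa)$ at every scale, and it does not affect the flow of Section 4. By the additional factor $1/M$, all anchored kernels with at least four legs contract. So their norm stays $O(N)$.

Write the two-legged anchored kernels as $\kappa\,\mathsf w(k)$ for $\eta\psi$ and $\kappa^2\Gamma$ for $\eta\eta$. The second one does not enter the flow. By (W) and Lemma 5, $\mathsf w$ changes in step $j$ by $O(N\ell_j)$. Hence
$$\mathsf w=1+o(1),$$
and by (V), $\mathsf w(k)-\mathsf w(0,\mathbf k)=O(\ell_j)$ on $\mathcal S_j$ during step $j$.

We claim that at scale $j_*$, $\Gamma$ has norm $O(1)$ on every sector. Here the norm includes the weighted sum over time differences. Up to $O(\ell_j)$ and a sign, step $j$ adds to $\Gamma$ the time kernel of $\mathsf w^2C_j$.

- At nonzero time differences this kernel is $O((\Omega/\varepsilon_j)^3)$, by the weight.
- At equal times it is $\mathsf w(0,\mathbf k)^2\int c_j\,dk_0/2\pi+O(\varepsilon_j^{0.1})$. The integral is a smooth odd function of $y/\varepsilon_j$, so it is $O(\Omega/\varepsilon_j)$.

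These bounds are summable, and $C_{\rm UV}$ contributes $O(1)$. This proves the claim.

### 5.2 Inserting $K_\alpha$

Now apply the symbols of the operators $e^{-\tau K_\alpha}$, as functions of $\partial/\partial\eta$, and put $\eta=0$. By Wick's theorem this is one more Gaussian integration, over $\eta$ and an auxiliary field $\xi$.

Its vertices are the action obtained so far, without the two-legged anchored terms, and $\tau K_\alpha(\xi+\mathsf w\psi)$ at each time in $\tau\mathbb Z$. Up to signs its covariances are as follows:

- $\langle\eta\eta\rangle=0$.
- $\langle\eta\xi\rangle$ is $1/\kappa$ at equal times and zero otherwise.
- $\langle\xi\xi\rangle$ is $\Gamma$, plus the time-ordered unit covariance within each time slice, which comes from the Dyson series of $e^{-\tau K_\alpha}$.

All of them may be cut off smoothly to $|e|<\Omega$. In each sector they then have weighted sums $O(1)$ and squared determinant bounds $O(\Omega\ell)$. These are the bounds for a step at scale $j_*$. So Lemma 5 and (W) apply, with Wick ordering by $D_{j_*}$ together with the auxiliary covariance not yet integrated. The vertices have norm $O(1/s)$.

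Wick ordering $K_0$ produces a two-legged kernel with $\nu\lesssim\ell$, because the constraint $|\mathbf k+\mathbf k'|\le\Omega$ leaves $O(1)$ sectors for the contracted line. For $\alpha=0$, every further two-legged term in (W) has $r\ge3$ or contains a two-legged vertex.

The result is anchored. But kernels with $n\le6$ legs in $\mathcal S_{j_*}$ are translation invariant in time, since $6\Omega<2\pi/\tau$. For $\alpha=0$ the outcome is
$$V\ \longmapsto\ V+K_0(\mathsf w\psi)+O(s^{-2}),\qquad\nu(\mathcal W_2)\lesssim\ell, \tag{16}$$
and the higher kernels remain $O(s^{-2})$.

For $\alpha=\Delta$ the two-legged kernel has a normal part $\mathsf m$ and a pairing part $\mathsf a$. On $\mathcal S_{j_*+1}$,
$$\mathsf a=-\Delta\,\varphi(\theta)+o(\Delta),\qquad\mathsf m=O(\Delta^2/\Omega+\Omega\ell). \tag{17}$$
Compared with $\alpha=0$, the other kernels change by $O(\Delta/(s\Omega))$, and the constant term by $O(\Delta^2+\Omega^2\ell)$.

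### 5.3 Below the pairing scale

We continue the flow from $j_*$ to $J$, which takes $O(s)$ steps.

*The case $\alpha=0$.* As long as $N\le U^{1/20}$, (W) and Lemma 5 keep $\nu(\mathcal W_2)$ negligible. So (7), (9) and (13) hold up to negligible errors.

Let $[F]_2^2=\iint d\theta\,d\theta'\sup|F|^2$, the supremum being over momenta at the given angles. The pp amplitude of $K_0$ is $s^{-1}\varphi\otimes\varphi$, and it cancels the leading term of (15). In the ph channel $K_0$ is supported on a negligible set of angles. After one step, therefore,
$$[F^{\rm pp}]_2=o(1/s),\qquad[F^{\rm pp}]\lesssim1/s,\qquad[F^{\rm ph}]\lesssim s^{-2}. \tag{18}$$

By (9), up to negligible terms, $[F]_2$ grows at a rate $O([F]_2^2)$ and $[F]$ at a rate $O([F]\,[F]_2)$. Hence (18) persists for $O(s)$ steps.

In (13), count (16) as an increment of size $O(1/s)$ at scale $j_*$. Induction gives $d_j\lesssim1/s$ and $a_j\lesssim s^{-2}$. Therefore $N\lesssim1/s$ down to scale $J$.

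*The case $\alpha=\Delta$.* Put $\zeta_j=\Delta/\varepsilon_j\lesssim s^{-1/4}$. We show by induction that, up to negligible terms,
$$|\mathsf a|_j\lesssim\Delta,\qquad|\mathsf m|_j\lesssim\Delta\zeta_j,$$
and that the kernels with $n\ge4$ differ from those for $\alpha=0$ by $O(\zeta_j/s)$.

By Lemmas 4 and 5, one step multiplies the last difference by at most $1+O(1/s)$ in the four-legged part, and contracts it for $n\ge6$, up to feedback of relative size $O(1/s)$. It also adds $O(\zeta_j/s)$. Since $\zeta_{j+1}=M\zeta_j$, the bound is reproduced.

In (W) for the two-legged kernels, the terms with $r\ge3$ are negligible. This leaves
$$|\partial_t\mathsf m|\lesssim\Delta\zeta_j+|\mathsf m|/s,\qquad\partial_t\mathsf a=-\int dp\,F^{\rm pp}(\cdot,p)\,Y(p)\,\mathsf a(p)+O(\Delta\zeta_j),$$
where $F^{\rm pp}$ is the amplitude for $\alpha=0$. The sum of the $\zeta_j$ is $o(1)$. By (17) and the first bound in (18),
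$$\mathsf a_t=-\Delta\varphi+o(\Delta)$$
in $L^2(d\theta)$, uniformly in the radial variables. The second bound in (18) then gives $|\mathsf a|_j\lesssim\Delta$. This closes the induction.

The constant term $\mathcal W_0$ obeys, again by (W),
$$\partial_t\mathcal W_0=-\int dp\,2\operatorname{Re}(\overline{C_j}D_t)\,|\mathsf a|^2+O(|\mathsf m|^2)+O(\varepsilon^2\ell).$$
The last term is negligible compared with $\Delta^2$. By part 3 of Lemma 2, the constant terms at scale $J$ satisfy
$$\mathcal W_0(0)-\mathcal W_0(\Delta)=(1+o(1))\,\big(b(J)-b(j_*)\big)\,\Delta^2=(3+o(1))\,s\Delta^2. \tag{19}$$
The constant term of $W_J=\mathsf E_{-D_J}\mathcal W_J$ differs from $\mathcal W_0$ by $O(T^2)=o(s\Delta^2)$. So (19) holds for it too.

### 5.4 Positive temperature and finite volume

Let $\beta=1/T$ or $2/T$, and take $L$ large. We carry out the same operations in the actual system. We use the same covariances and subtract the same $Q_j$, restricted to the discrete momenta. In Section 5.2 we extract the same $\mathsf w$ and $\Gamma$, and leave any difference in the action.

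These operations are exact. Before step $j$ the remaining covariance is $\chi_j/A_j$. Moving $Q_j$ from the action into the measure turns it into
$$\frac{\chi_j}{A_j-\chi_jQ_j}=C_j+\frac{\chi_{j+1}}{A_{j+1}},$$
and produces a determinant. The cutoff $\chi_J$ vanishes at all Matsubara frequencies. Therefore, with $\tilde A=A_0-\sum_j\chi_jQ_j$,
$$\operatorname{Tr}\mathbb T_\alpha^{\beta/\tau}=Z_0\prod_k\Big(\frac{\tilde A(k)}{A_0(k)}\Big)^2\exp\big(-\beta L^2\,W^{\beta,L}_{J,0}\big). \tag{20}$$
Here $Z_0$ is the free partition function, and $W_{J,0}^{\beta,L}$ is the constant term of the last action.

*The last factor.* Let $\delta_j$ be the norm of $W_j^{\beta,L}-W_j$, taken without the weight $(1+\varepsilon|x|)^3$. Lemmas 4 and 5 also hold without the weight. They hold in the actual system too, since $T\le\varepsilon_j$ for $j<J$. One step is thus a Lipschitz map with constant at most $M^2$.

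For the same input, the tree expansions in the two systems differ only through the periodization of the entries of the determinants. As $L\to\infty$ the spatial periodization has no effect, by dominated convergence. By Lemma 2, the periodization in time changes an entry by at most
$$\mathrm{const}\cdot\varepsilon\ell\,(T/\varepsilon)^3(1+\varepsilon|x_0|)^3 .$$
The analogous bounds hold for $C_{\rm UV}$ and $\Gamma$. Interpolate linearly between the two covariances, and expand the differentiated entry out of the determinant. The weights in $W_j$ absorb the last factor. In the limit $L\to\infty$ this gives
$$\delta_{j+1}\le M^2\delta_j+C\,\|W_j\|\,(T/\varepsilon_j)^3 .$$
The step of Section 5.2 satisfies the same inequality with another constant in place of $M^2$.

Hence $\delta_j\lesssim(T/\varepsilon_j)^3$. Moreover $\delta_j=o(1)$ throughout, because $T/\Omega=o(1)$ and $\|W_j\|=o(1)$ after scale $j_*$. So all expansions converge. The constant terms differ in total by at most
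$$C\sum_{j<J}\varepsilon_j^2(T/\varepsilon_j)^3\lesssim T^2.$$

*The first two factors.* They do not depend on $\alpha$. As $L\to\infty$, their logarithm divided by $\beta L^2$ tends to a constant independent of $\beta$, plus
$$2\int\frac{d\mathbf k}{(2\pi)^2}\Big(\frac1\beta\sum_{k_0}-\int\frac{dk_0}{2\pi}\Big)\log|\tilde A(k)| .$$
By (2), $|\partial_{k_0}^3\log|\tilde A||\lesssim(|k_0|+|e|)^{-3}$. For $|e|\ge T$, the Euler–Maclaurin formula bounds the bracket by $O(T^3/e^2)$. For $|e|<T$, replace $|\tilde A|^2$ by $|\tilde A|^2+T^2$. This changes both the sum and the integral by $O(T)$, and the same formula then gives $O(T)$. The integral over $\mathbf k$ is therefore $O(T^2)$.

Define $f(\alpha)$ as the constant term of $W_J$ minus the $\beta$-independent constant above. Then (20) gives (5), and (19) gives (6). ∎

## 6. Discussion

Above the pairing scale, the main point is that the four-legged kernel stays small although $U\log(1/\varepsilon)$ becomes large. The repulsion is screened in the Cooper channel, and the particle–hole bubbles telescope.

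Below that scale we never expand around the true state. The operator $K_0$ cancels the attraction exactly, so the pair susceptibility of the modified model is just the logarithm of the ratio of scales. Once this logarithm exceeds $s$, a pair field gains more energy than it costs to linearize $K_0$.

The argument gives pairing over distances of order $1/\Omega$. It does not give long-range order in the ground state, an excitation gap, or a Kosterlitz–Thouless transition. These would require control of the phase of the pair field at much longer distances.

The condition $S_E\subset(-\pi/3,\pi/3)^2$ excludes umklapp for four and six legs. It enters through Lemmas 3 and 4. The sector counting is specific to two dimensions, while the argument of Section 3 is not.

## Appendix A. Proof of Lemma 3

Let $\mathcal N$ be the square of the gauge function of the interior of $S$. It is even and homogeneous of degree two, and its Hessian is bounded above and below. We have $\mathcal N(\mathbf k_i)=1+O(\varepsilon)$.

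Write $\mathbf a=\mathbf k_1+\mathbf k_2$, $\mathbf b=\mathbf k_1+\mathbf k_3$, $\mathbf c=\mathbf k_1+\mathbf k_4$, with $|\mathbf c|\le|\mathbf b|\le|\mathbf a|$. The points $\mathbf k_1,-\mathbf k_4,-\mathbf k_3,\mathbf k_2$ are $\frac12(\mathbf a\pm\mathbf b\pm\mathbf c)$.

Let $\mathbf n_\pm$ be the mean of $\nabla\mathcal N$ over the segment $\frac12(\mathbf a\pm\mathbf b+u\mathbf c)$, $|u|\le1$. Then $\mathbf c\cdot\mathbf n_\pm=O(\varepsilon)$. It therefore suffices to show $|\mathbf n_+\wedge\mathbf n_-|\gtrsim|\mathbf b|$. We may assume $|\mathbf b|\ge C\varepsilon$.

Suppose first that $|\mathbf b|\le\delta_0$, a small constant. Then $\mathbf n_+-\mathbf n_-=\mathcal H\mathbf b$, where $\mathcal H$ is a mean of the Hessian near $\mathbf k_1$. By homogeneity $\mathbf n_+=\mathcal H\mathbf k_1+O(|\mathbf b|)$. The chord $\mathbf b$ is nearly tangent at $\mathbf k_1$, so $|\mathbf k_1\wedge\mathbf b|\gtrsim|\mathbf b|$. The claim follows since $\det\mathcal H\gtrsim1$.

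Suppose next that $|\mathbf b|>\delta_0$ and $|\mathbf c|\le\delta_1\ll\delta_0$. Then $\mathbf n_\pm$ are close to the gradients at $\mathbf k_1$ and $\mathbf k_2$. These points are separated from each other and from each other's antipodes, so $|\mathbf n_+\wedge\mathbf n_-|\gtrsim1$.

The case $|\mathbf c|>\delta_1$ cannot occur for small $\varepsilon$. By compactness it is enough to exclude it for $\varepsilon=0$. The points $\mathbf k_1,\mathbf k_4,-\mathbf k_2,-\mathbf k_3$ lie on $S\cap(S+\mathbf c)$, which has at most two elements. Since $\mathbf a,\mathbf b\ne0$, this forces $\mathbf k_2=\mathbf k_3$ and $\mathbf k_1=\mathbf k_4$. But then $\mathbf a=0$. ∎

## Appendix B. Proof of Proposition 1

We have
$$\mathcal L(\mathbf q)=\int_0^1dx\int\frac{d\mathbf p}{(2\pi)^2}\,\delta\big((1-x)E(\mathbf p)+xE(\mathbf p+\mathbf q)\big).$$
After a shift of $\mathbf p$, the argument of the delta function is $\sum_i2r_i(1-\cos p_i)-\eta$, where
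$$r_i^2=1-4x(1-x)y_i,\qquad y_i=\sin^2(q_i/2),\qquad\eta=\epsilon_F+2(r_1+r_2-2).$$
For $\mathbf q=\mathbf k+\mathbf k'$ with $\mathbf k,\mathbf k'\in S_E$, the argument has a zero, so $\eta\ge0$. Using $2\sin(p_i/2)$ as variables,
$$4\pi\mathcal L=\int_0^1\frac{dx}{\sqrt{r_1r_2}}\oint\frac{d\phi}{2\pi}\Big(1-\frac{\eta\cos^2\phi}{4r_1}\Big)^{-1/2}\Big(1-\frac{\eta\sin^2\phi}{4r_2}\Big)^{-1/2}.$$
This is analytic in $(y_1,y_2,\epsilon_F)$ near zero. Since $y_i=O(\epsilon_F)$, expansion gives
$$4\pi\mathcal L=\mathrm{const}+\Big(\frac1{12}+O(\epsilon_F)\Big)(y_1+y_2)+\frac7{160}(y_1^2+y_2^2)-\frac1{80}y_1y_2+O(\epsilon_F^3).$$

Now $2y_i=1-\cos k_i\cos k_i'+\sin k_i\sin k_i'$. Decompose $L^2(\mu)$ by the parities in $k_1$ and $k_2$, and omit terms of order $\epsilon_F^3$.

*Odd in both variables.* The kernel $4\pi\mathcal L$ reduces to $-\frac1{320}\,u\otimes u$, with $u=\sin k_1\sin k_2$.

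*Even in both variables.* On $S_E$ the sum $\cos k_1+\cos k_2$ is constant. Put $w=\cos k_1-\cos k_2$. After the constants are projected out, the kernel is
$$\Big(-\frac1{48}+\frac{21}{640}+\frac1{640}\Big)\,w\otimes w=\frac{13}{960}\,w\otimes w\ \ge\ 0 .$$

*Odd in $k_i$ only.* The kernel is $\sin k_i\sin k_i'\,\big(\frac1{24}+\xi(\mathbf k)+\xi(\mathbf k')\big)$, with $\xi=O(\epsilon_F)$. Completing the square shows that it is at least $-C\epsilon_F^3$.

Finally, $\mu(S_E)=(1+O(\epsilon_F))/4\pi$, and the mean of $u^2$ is $(1+O(\epsilon_F))\,\epsilon_F^2/8$. So the lowest eigenvalue is simple, lies in the first class, and has the stated value. Its eigenfunction is even, and it is smooth because the kernel is. ∎
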